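\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cM}{\mathring{M}}
\newcommand{\pM}{\partial M}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\td}{\widetilde}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Boundary Rigidity of Asymptotically Hyperbolic Surfaces]{Boundary Rigidity and Entanglement Wedges of Asymptotically Hyperbolic Surfaces}
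\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that simple asymptotically hyperbolic surfaces are boundary rigid. More generally, if the renormalized distance of an arbitrary asymptotically hyperbolic surface is smooth on a boundary arc, then its restriction to that arc determines the metric on the entire entanglement wedge of the arc. The main tool is a Carleman estimate for the geodesic vector field, which also yields a support theorem for the X-ray transform on tensors of every rank.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the recovery of an asymptotically hyperbolic metric $g$ on a surface from its \textit{renormalized boundary distance}
\begin{equation}\label{eq:D}
D_g(y_1,y_2)=\lim_{\e\to0}\Big(\rho\big((\e,y_1),(\e,y_2)\big)+2\log\e\Big),\qquad y_1\ne y_2\in\pM,
\end{equation}
where $\rho$ is the Riemannian distance and the coordinates are those of \eqref{eq:normal} below. We ask whether $D_g$ determines $g$, and which part of the surface is determined when $y_1,y_2$ range only over an arc of the boundary.

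To describe the setting, let $M$ be a compact connected surface with boundary and let $\cM$ be its interior. A metric $g$ on $\cM$ is \textit{asymptotically hyperbolic} (AH) if, for a boundary defining function $x$, the tensor $\ov g=x^2g$ extends to a smooth metric on $M$ and $|dx|_{\ov g}=1$ on $\pM$. Each choice of a metric on $\pM$ singles out a defining function and a collar neighborhood in which
\begin{equation}\label{eq:normal}
g=\frac{dx^2+h(x,y)^2dy^2}{x^2},
\end{equation}
with $h$ smooth and positive and $h(0,y)^2dy^2$ the chosen metric. Every AH surface below comes with such a choice. Following Graham, Guillarmou, Stefanov and Uhlmann \cite{GGSU}, we call $g$ \textit{simple} if every geodesic tends to $\pM$ in both time directions and no non-trivial Jacobi field tends to zero at both ends of a geodesic. Simple AH surfaces may have regions of positive curvature.

The boundary rigidity problem for simple AH manifolds was posed in \cite{GGSU} as the counterpart of Michel's problem \cite{Mic}, which Pestov and Uhlmann \cite{PU} solved for compact simple surfaces. The authors of \cite{GGSU} recovered the Taylor series of the metric at $\pM$, treated real analytic metrics, and proved deformation rigidity in non-positive curvature. Lefeuvre \cite{Lef} proved rigidity for pairs of negatively curved AH surfaces, and Humbert and Mu\~noz-Thon \cite{HM} proved it for pairs of simple AH metrics in the same conformal class. On the linear side, Eptaminitakis \cite{Ept} obtained a stability estimate for the X-ray transform as a step toward this problem. Our first result solves the problem in dimension two.

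\begin{theorem}\label{thm:global}
Let $(\cM,g)$ be a simple AH surface and let $(\cM',g')$ be any AH surface with $\p M'=\pM$. If $D_g=D_{g'}$, then there is a diffeomorphism $\Psi:M\to M'$ with $\Psi|_{\pM}=Id$ and $\Psi^*g'=g$.
\end{theorem}

Theorem \ref{thm:global} follows from a result with partial data, in which neither metric is assumed simple. Call a geodesic from $y_1$ to $y_2$ \textit{minimizing} if its renormalized length equals $D_g(y_1,y_2)$. By an \textit{open arc} we mean a connected, open, proper subset of a boundary circle. The \textit{wedge} $W_A\subset\cM$ of an open arc $A$ is the union of the minimizing geodesics with both endpoints in $A$. On a simple surface it is the region between $A$ and the geodesic joining the endpoints of $A$. The main result of the paper is the following.

\begin{theorem}\label{thm:wedge}
Let $(\cM,g)$ and $(\cM',g')$ be AH surfaces, and let an open arc $A\subset\pM$ be identified by a diffeomorphism with an open arc of $\p M'$. Suppose that $D_g=D_{g'}$ on $(A\times A)\setminus\mathrm{diag}$ and that this function is smooth. Then $W_A\cup A$ and $W'_A\cup A$ are open, and there is a diffeomorphism
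\[
\Psi:W_A\cup A\to W'_A\cup A\quad\text{with}\quad\Psi^*g'=g .
\]
Near $A$ it is the identity in the coordinates \eqref{eq:normal} of the two metrics.
\end{theorem}

The smoothness assumption concerns only the data. It holds for every arc on a simple surface, and for every sufficiently short arc on an arbitrary AH surface (Lemma \ref{lm:infinity}). In particular, \textit{every} AH surface is determined near infinity by $D_g$, regardless of topology, trapping or conjugate points. The region in Theorem \ref{thm:wedge} is optimal: a small, compactly supported perturbation of a simple metric outside $\ov{W_A}$ does not change $D_g$ on $A\times A$.

The terminology comes from the AdS/CFT correspondence. When $\cM$ is a disc which is a static slice of the bulk, the Ryu--Takayanagi formula \cite{RT} identifies $D_g$, up to normalization, with the entanglement entropy of boundary intervals, and $W_A$ is the slice of the entanglement wedge of $A$. Theorem \ref{thm:wedge} confirms in this setting the expectation that the state on $A$ determines the geometry of its wedge; see \cite{CKNV}, and \cite{PR} for the link between holography and boundary rigidity.

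The proof rests on a support theorem for the X-ray transform $If(\g)=\int_\R f(\dot\g,\dots,\dot\g)\,dt$ on symmetric tensors. We write $d^s$ for the symmetrized covariant derivative.

\begin{theorem}\label{thm:support}
Let $(\cM,g)$ be a simple AH surface, let $A$ be an open arc or all of $\pM$, and let $f\in x^{1-m}C^\infty(M;S^mT^*M)$, $m\ge0$. Suppose that $If(\g)=0$ for all geodesics with both endpoints in $A$. If $m=0$, then $f=0$ on $W_A$. If $m\geq1$, then $f=d^sp$ on $W_A$ for some $p\in x^{2-m}C^\infty(W_A\cup A;S^{m-1}T^*M)$.
\end{theorem}

For $A=\pM$ this is proved in \cite{GGSU} when $m\le1$, and for all $m$ in non-positive curvature; see \cite{EMZ} and \cite{EGre} for further results with full data on AH surfaces. Local injectivity near infinity was shown in \cite{EG} for functions in dimension at least three, under an evenness condition on the metric. That work builds on the method of \cite{UV}, which also underlies the local rigidity theorem of \cite{SUV} and which does not apply to surfaces. For compact surfaces, local rigidity near a strictly convex boundary point and lens rigidity in the non-trapping case are the subject of the recent preprint \cite{AL}. Those results concern a boundary at finite distance, and our proofs do not use them.

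We now describe the proof. On a simple surface we attach to each arc $B$ an explicit non-negative first integral $U$ of the geodesic flow. It vanishes outside the wedge of $B$, and its fiber average is strictly subharmonic on the whole wedge. We complete $U$ to a fiberwise antiholomorphic function $\Omega$ and conjugate the geodesic vector field by $e^{\tau\Omega}$. The Pestov identity then becomes a Carleman estimate, and Theorem \ref{thm:support} follows as $\tau\to\infty$. The use of holomorphic integrating factors to produce a connection of large curvature is due to Paternain, Salo and Uhlmann \cite{PSU12,PSU13}, following \cite{SU}, and it was carried to AH surfaces in \cite{EGre}. What gives a local result here is that our factor is identically $1$ outside the wedge.

The nonlinear problem is reduced to the linear one without linearizing. As in \cite{PU}, we compare the fiberwise Hilbert transforms of corresponding first integrals of $g$ and $g'$; the first integrals are supplied by the results of \cite{Ept}. This associates to each $f\in C_c^\infty(\cM)$ a function $f'$ on $W_A'$ whose gradient has the same flux as that of $f$ across corresponding geodesics. By the support theorem, $f'$ vanishes on a wedge whenever $f$ does. We deduce that three $g$-geodesics pass through a point exactly when the corresponding $g'$-geodesics do, and this defines the isometry. Constructing an isometry from such concurrences is an idea of Otal \cite{Ota}, also used in \cite{Lef}; there the concurrences are obtained from negative curvature.

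Our arguments are two-dimensional and establish uniqueness only. It would be interesting to have a quantitative form of Theorem \ref{thm:wedge}, and to know how much of the wedge is determined when $D_g$ is not smooth.

Section \ref{sec:flow} contains the facts about geodesics that hold on all AH surfaces. In Section \ref{sec:weight} we construct the weight, and in Section \ref{sec:carleman} we prove the Carleman estimate and Theorem \ref{thm:support}. Section \ref{sec:simple} proves Theorem \ref{thm:wedge} for two simple metrics. In Section \ref{sec:general} we remove that assumption and prove Theorems \ref{thm:wedge} and \ref{thm:global}. Throughout, primes refer to objects associated with $g'$ and dots denote derivatives. The notation $B\Subset A$ means that $B$ is an open arc with $\ov B\subset A$.

\section{Geodesic Flow of AH Surfaces and the Renormalized Distance}\label{sec:flow}

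In this section $(\cM,g)$ is an arbitrary AH surface. The description of the flow is the two-dimensional case of \cite[\S2]{GGSU}. Fix $\e_0>0$ such that \eqref{eq:normal} holds and $|x\p_xh|\le h/2$ for $x\le2\e_0$. We extend $x$ to $M$ so that $x\ge2\e_0$ outside this collar and $|dx|_g\le x$ everywhere. Thus $\log x$ is $1$-Lipschitz. In the collar the Gauss curvature is
\begin{equation}\label{eq:K}
K=-1+h^{-1}\big(x\p_xh-x^2\p_x^2h\big),
\end{equation}
so that $|K+1|+|dK|_g\le Cx$ on $\cM$.

Let $X$ be the generator of the geodesic flow $\varphi_t$ on the unit tangent bundle $S\cM$. In the collar we write unit vectors as $\cos\theta\,x\p_x+\sin\theta\,h^{-1}x\p_y$. Then
\begin{equation}\label{eq:X}
X=\cos\theta\,x\p_x+\sin\theta\,\frac xh\,\p_y+\sin\theta\Big(1-\frac{x\p_xh}{h}\Big)\p_\theta .
\end{equation}
A unit vector is \textit{outgoing} if $x\le\e_0$ and $\cos\theta\le0$. By \eqref{eq:X} it remains outgoing for $t\ge0$, and its angle $\vartheta\in[0,\pi/2]$ with $-\p_x$ satisfies $\frac d{dt}\tan(\vartheta/2)=-(1-x\p_xh/h)\tan(\vartheta/2)$. This gives first $\tan(\vartheta/2)\le e^{-t/2}$, then $\log x(t)=\log x(0)-t+O(1)$, and finally
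\begin{equation}\label{eq:out}
x(t)\le Cx(0)e^{-t},\qquad|\sin\theta(t)|\le Ce^{-t},\qquad|y(t)-y(0)|\le Cx(0),\qquad t\geq 0,
\end{equation}
uniformly for outgoing initial vectors.

Let $\eta=h\sin\theta/x$ be the $dy$-component of the dual covector. Where $\cos\theta\ne0$ we may use the coordinates $(x,y,\eta)$, in which
\begin{equation}\label{eq:Xbar}
x^{-1}X=\cos\theta\,\p_x+\frac{x\eta}{h^2}\p_y+\frac{x\eta^2\p_yh}{h^3}\p_\eta,\qquad\cos\theta=\pm\big(1-x^2\eta^2/h^2\big)^{1/2}.
\end{equation}
This vector field is smooth up to $x=0$ and transverse to it. Hence a geodesic which tends to $\pM$ as $t\to\pm\infty$ has a limit $(y_\pm,\eta_\pm)$, its \textit{boundary covector}. Either boundary covector determines the geodesic up to a time shift, and the dependence is smooth in both directions. Near the forward end,
\begin{equation}\label{eq:end}
y=y_+-\frac{\eta_+x^2}{2h(0,y_+)^2}+O(x^3),
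\end{equation}
smoothly in $(x,y_+,\eta_+)$. It also follows that a smooth solution of $Xu=0$ near $\pM$ extends smoothly to $x=0$ in the coordinates $(x,y,\eta)$, for each sign of $\cos\theta$.

A \textit{first integral} is a smooth solution of $Xu=0$. It is \textit{even} if $u(z,-v)=u(z,v)$. By \textit{b-derivatives} we mean iterated derivatives with respect to $x\p_x,\p_y,\p_\theta$, including the one of order zero. A smooth function is \textit{tempered} if each of its b-derivatives is bounded by some power of $1/x$. It is \textit{flat at $A$} if all of its b-derivatives are $O(x^N)$ for all $N$, locally uniformly near the points of $A$.

\begin{lemma}\label{lm:integrals}
Let $\sigma>0$.
\begin{enumerate}[(a)]
\item If all b-derivatives of $F$ are $O(x^\sigma)$, locally uniformly near the points of an open arc $A$, then the same holds for $\int_0^\infty F\circ\varphi_t\,dt$ on the set of outgoing vectors.
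\item If $g$ is simple and all b-derivatives of $F\in C^\infty(S\cM)$ are $O(x^\sigma)$, then $\int_\R F\circ\varphi_t\,dt$ is a tempered first integral.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinates $(\log x,y,\theta)$ the coefficients of \eqref{eq:X} are bounded together with all their derivatives. By \eqref{eq:out}, their Jacobian matrix along an outgoing orbit is $\mathrm{diag}(0,0,-1)+O(e^{-t})$. The linearized flow from time $s$ to time $t\ge s\ge0$ is therefore uniformly bounded. By induction, the higher derivatives of $\varphi_t$ grow at most polynomially in $t$. Since $x(t)^\sigma\le Cx(0)^\sigma e^{-\sigma t}$, we obtain (a).

For (b), a geodesic which leaves the compact set $\{x\ge\e_0\}$ is outgoing from then on. No geodesic is trapped, so the time spent in this set is uniformly bounded. Applying \eqref{eq:out} in reverse time, we see that any unit vector over $z$ becomes outgoing after a time $T\le C(1+|\log x(z)|)$. The derivatives of order $l$ of $\varphi_t$, $0\le t\le T$, are $O(e^{C_lT})$, and so they are bounded by powers of $1/x(z)$. Now split the integral over $[0,\infty)$ at $T$ and use (a). The integral over $(-\infty,0]$ is treated in the same way.
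\end{proof}

We turn to the distance. The curves $y=\mathrm{const}$ have arclength parameter $\log x$, so the expression in \eqref{eq:D} is non-increasing as $\e\downarrow0$. A curve of $\ov g$-length $\delta$ which starts on $\{x=\e\}$ has $g$-length at least
\begin{equation}\label{eq:lower}
\int_0^\delta\frac{ds}{\e+s}\ge\log(\delta/\e).
\end{equation}
Hence the limit \eqref{eq:D} exists and is finite. The \textit{renormalized length} of a geodesic from $y_1$ to $y_2$ is
\[
L(\g)=\lim_{T\to\infty}\big(2T+\log x(\g(-T))+\log x(\g(T))\big).
\]
By \eqref{eq:Xbar} it exists and depends smoothly on $\g$. By \eqref{eq:end}, $\g$ passes within distance $O(\e)$ of the points $(\e,y_j)$, so $L(\g)\ge D_g(y_1,y_2)$. If equality holds, then $\g$ is a shortest curve between any two of its points.

\begin{lemma}\label{lm:minimizers}
\begin{enumerate}[(a)]
\item Let $Q$ be a neighborhood in $M$ of $y_0\in\pM$. If $y_1\ne y_2$ are close to $y_0$ and $\e$ is small, all shortest curves from $(\e,y_1)$ to $(\e,y_2)$ lie in $Q$.
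\item Any two distinct boundary points $y_1,y_2$ are joined by a minimizing geodesic. If $D_g$ is differentiable at $(y_1,y_2)$, this geodesic is unique, and its boundary covectors satisfy
\begin{equation}\label{eq:covectors}
\eta_-=-\p_{y_1}D_g(y_1,y_2),\qquad\eta_+=\p_{y_2}D_g(y_1,y_2).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:lower}, a competitor which leaves $Q$ has length at least $2\log(\delta/\e)$, where $\delta>0$ depends only on $Q$. The path which rises to $x=|y_1-y_2|$, moves horizontally and descends has length at most $2\log(|y_1-y_2|/\e)+C$.

(b) Let $\sigma_\e$ be a shortest curve from $(\e,y_1)$ to $(\e,y_2)$. By the last inequality in \eqref{eq:out}, the maximum of $x$ on $\sigma_\e$ stays away from $0$. Along a sequence $\e\to0$, the tangent vectors at the maximum points converge. The limiting geodesic $\g$ is a shortest curve between any two of its points, so it becomes outgoing in both time directions. By continuous dependence for the flow of \eqref{eq:Xbar}, its endpoints are $y_1,y_2$ and $L(\g)=D_g(y_1,y_2)$.

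Now move $\g$ for time $s$ by the flow of $\chi\p_y$, where $\chi$ is supported near $y_2$ and equals $1$ close to $y_2$. The change of speed and its $s$-derivatives are $O(\sin^2\theta)=O(e^{-2t})$ as $t\to\infty$. So the renormalized length of the new curve is smooth in $s$, and by the first variation formula its derivative at $s=0$ is $\lim_{t\to\infty}g(\p_y,\dot\g)=\eta_+$. This length is at least $D_g(y_1,y_2+s)$, with equality at $s=0$. This proves the second formula in \eqref{eq:covectors}. The first follows by reversing $\g$, and uniqueness follows from either.
\end{proof}

When the minimizing geodesic between the endpoints of an arc $B=(y_1,y_2)$ is unique, we denote it by $\g_B$. We orient it from $y_1$ to $y_2$ and normalize time so that $t-\log x(\g_B(t))\to0$ as $t\to-\infty$.

\section{Visual Angles and a Subharmonic Weight}\label{sec:weight}

In this section and the next, $(\cM,g)$ is simple. We use the following facts from \cite[\S5]{GGSU}. The exponential map at each point is a diffeomorphism onto $\cM$, and $M$ is a disc. Any two distinct boundary points are joined by exactly one geodesic. Finally,
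\begin{equation}\label{eq:smooth}
\rho(z,\td z)+\log x(z)+\log x(\td z)\ \text{ extends smoothly to }(M\times M)\setminus\mathrm{diag}.
\end{equation}
In particular, $D_g$ is smooth and all geodesics are minimizing. We fix an orientation, write $v^\perp$ for the rotation of $v$ by $\pi/2$, and let $V$ be the generator of rotations on $S\cM$.

By \eqref{eq:smooth}, the Busemann function $\beta(z,y)=\lim_{\td z\to y}\big(\rho(z,\td z)+\log x(\td z)\big)$ is smooth on $\cM\times\pM$. Consider a geodesic from $z$ with forward boundary covector $(y,\eta)$. Differentiating $\rho(z,\td z)$ and letting $\td z\to y$ along this geodesic, we find that its initial velocity is
\begin{equation}\label{eq:busemann}
v_y(z):=-\nabla_z\beta(z,y),\qquad\text{and that}\qquad\eta=\p_y\beta(z,y).
\end{equation}
Thus the endpoint map $S_z\cM\to\pM$ has the smooth left inverse $y\mapsto v_y(z)$, and so it is a diffeomorphism of circles. Put
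\[
P(z,y)=|\p_yv_y(z)|_g>0,\qquad\kappa_y=-\dive v_y .
\]
These are the density of the visual angle and the curvature of the horocycles based at $y$.

\begin{lemma}\label{lm:horo}
There are constants $c,C>0$ such that
\begin{enumerate}[(a)]
\item $\kappa_{y_1}+\kappa_{y_2}\ge c$ on the geodesic joining $y_1$ and $y_2$, for all $y_1\neq y_2$;
\item $c\,x(z)\le P(z,y)\le C/x(z)$ for all $z,y$;
\item $|v_y^\perp\kappa_y|\le Cx$ on $\cM$, for all $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:out} and the bound on the time spent in $\{x\ge\e_0\}$, the integral $E(\g)=\int_\g|K+1|\,dt$ is bounded uniformly in $\g$, and it tends to $0$ with $\max_\g x$. The Volterra equation
\[
j_+(t)=e^{-t}-\int_t^\infty\sinh(s-t)\big(K(\g(s))+1\big)j_+(s)\,ds
\]
and its time reversal define solutions $j_\pm$ of the Jacobi equation $\ddot j+Kj=0$ with
\begin{equation}\label{eq:jost}
|e^{\pm t}j_\pm-1|+|e^{\pm t}\p_tj_\pm\pm1|\le CE(\g),\qquad t\in\R.
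\end{equation}
Moreover $e^{\pm t}j_\pm\to1$ as $t\to\pm\infty$, and $j_\pm$ spans the solutions which tend to zero at $\pm\infty$. The Wronskian $\calW=j_+\p_tj_--j_-\p_tj_+$ depends continuously on $\g$, and by simplicity it never vanishes. By \eqref{eq:jost} it is close to $2$ unless $\g$ meets a fixed compact set. Since $S\cM$ is connected, $\calW\ge c>0$.

Fix $y$ and parametrize the geodesics ending at $y$ by $\eta=\eta_+$. Let $j$ be the normal component of the corresponding variation field along one of them, say $\g$. By \eqref{eq:end}, $|j|/x$ is a smooth function of $(x,\eta)$ near the forward end, with value $1/(2h(0,y))$ at $x=0$. In particular $j$ is a multiple of $j_+$. The gradient of $\p_y\beta(\cdot,y)$ is normal to $\g$ and has length $P$. Differentiating the second identity in \eqref{eq:busemann} with respect to $\eta$ therefore gives
\begin{equation}\label{eq:Pj}
P(\g(t),y)\,|j(t)|=1 .
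\end{equation}
It follows that $j_+>0$ and that $\kappa_y=-\p_tj_+/j_+$ along $\g$. The function $\kappa_y$ solves the Riccati equation $\dot\kappa=K+\kappa^2$ on all of $\R$, which forces $|\kappa_y|\le\sup|K|^{1/2}$. The same statements hold for the reversed geodesic, and we get
\[
\calW=j_+j_-\,(\kappa_{y_1}+\kappa_{y_2}),
\]
where $y_1,y_2$ are the endpoints of $\g$. Since $j_+j_-\le C$, this proves (a). It also gives $j_+j_-\ge c$, and hence
\begin{equation}\label{eq:jsize}
ce^{-t}\le j_+(t)\le Ce^{-t},\qquad t\in\R.
\end{equation}

Let $z=\g(0)$. By \eqref{eq:Pj} and \eqref{eq:jsize}, $1/P(z,y)$ is uniformly comparable to
\[
\lim_{t\to\infty}e^t|j(t)|=\frac{e^{\beta(z,y)}}{2h(0,y)} .
\]
As $\log x$ is $1$-Lipschitz, $\beta(z,y)\ge\log x(z)$. For a fixed point $o$ we also have $\beta(z,y)\le\rho(z,o)+\beta(o,y)\le C-\log x(z)$. This proves (b).

For (c), drop the subscript $y$. We have $[v,v^\perp]=\kappa v^\perp$ and $v\kappa=K+\kappa^2$. Hence $v(v^\perp\kappa)=v^\perp K+3\kappa\,v^\perp\kappa$, that is,
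\[
\frac d{dt}\big(j_+^3\,v^\perp\kappa\big)=j_+^3\,v^\perp K .
\]
Near the forward end, $\kappa=-\cos\theta\,x\p_xj/j$ is a smooth function of $(x,\eta)$, and $v^\perp=j^{-1}\big(\p_\eta-g(\p_\eta,v)v\big)$. So $v^\perp\kappa=O(1/x)$ along the fixed geodesic $\g$, and $j_+^3v^\perp\kappa\to0$ as $t\to\infty$. Integrating, and using \eqref{eq:jsize} and $x(\g(t))\le x(z)e^t$, we obtain
\[
|v^\perp\kappa(z)|\le C\int_0^\infty e^{-3t}x(\g(t))\,dt\le Cx(z).\qedhere
\]
\end{proof}

For an open arc $A$, the directions at $z$ which point to $A$ form an open arc of $S_z\cM$ of length
\[
\alpha_A(z)=\int_AP(z,y)\,dy .
\]
Therefore $W_A=\{\alpha_A>\pi\}$, and every geodesic through a point of $W_A$ has at least one endpoint in $A$. If $A$ is the complement of a point, then $W_A=\cM$. If $B$ has distinct endpoints, then $\g_B=\{\alpha_B=\pi\}$. This curve cuts the disc in two and $W_B$ is the part adjacent to $B$, so $W_B\cup B$ is open in $M$. Two distinct geodesics meet at most once. They meet exactly when their endpoints strictly interlace, and then they meet transversally. Consequently $W_B$ is convex, and a geodesic ray from a point of $W_B$ to a point of $B$ stays in $W_B$. Openness and these last two properties pass to $W_A=\bigcup_{B\Subset A}W_B$.

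We can now construct the weight. For a function $U$ on $S\cM$ we denote by $U_0$ its average over the fibers, and we use the Laplacian $\Delta=\dive\nabla$.

\begin{proposition}\label{prop:weight}
Let $B=(b_-,b_+)$ be an arc with distinct endpoints. There is an even first integral $U=U^B$ on $S\cM$ such that
\begin{enumerate}[(i)]
\item $0\le U\le1$ and $|VU|\le C/x$;
\item $U$ vanishes on all fibers over $\cM\setminus W_B$;
\item $\Delta U_0>0$ on $W_B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi(r)=e^{-\lambda/r}$ for $r>0$ and $\psi(r)=0$ for $r\le0$, where $\lambda>0$ will be chosen large. On a geodesic whose endpoints $y_1<y_2$ both lie in $B$, with either orientation, set
\[
U=\psi(y_1-b_-)\,\psi(b_+-y_2).
\]
On all other geodesics set $U=0$. The endpoints of a geodesic are distinct and depend smoothly on it, so $U$ is a smooth even first integral satisfying (ii). The derivative of an endpoint along $V$ has absolute value $1/P$, so (i) follows from Lemma \ref{lm:horo}(b).

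Write $\alpha_{st}$ for $\alpha_{(s,t)}$. The set of $v\in S_z\cM$ whose geodesic has both endpoints in $(s,t)$ has measure $2(\alpha_{st}(z)-\pi)_+$. The function $U$ is the superposition of the indicator functions of these sets with density $\dot\psi(s-b_-)\dot\psi(b_+-t)\,ds\,dt$. Regarding $y$ as a periodic real variable, we get
\begin{equation}\label{eq:U0}
\pi U_0(z)=\int_B\dot\psi(s-b_-)\,G_s(z)\,ds,\qquad G_s(z)=\int_{T(s,z)}^\infty\big(\alpha_{st}(z)-\pi\big)\dot\psi(b_+-t)\,dt .
\end{equation}
Here $T=T(s,z)>s$ is the smooth function defined by $\alpha_{sT}(z)=\pi$. Since $\p_t\alpha_{st}=P(z,t)$, we have $\nabla T=-P(z,T)^{-1}\nabla\alpha_{st}|_{t=T}$. Differentiating twice gives
\begin{equation}\label{eq:DG}
\Delta G_s=\frac{|\nabla\alpha_{st}|^2\big|_{t=T}}{P(z,T)}\,\dot\psi(b_+-T)+\int_T^\infty\Delta\alpha_{st}\;\dot\psi(b_+-t)\,dt .
\end{equation}

The connection form $\xi\mapsto g(\nabla_\xi v_y,v_y^\perp)$ is dual to $-\kappa_yv_y^\perp$. The difference of two such forms is the differential of the angle between the two vector fields. Thus
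\[
\pm\nabla\alpha_{st}=\kappa_sv_s^\perp-\kappa_tv_t^\perp .
\]
The field $v_y^\perp$ is a rotated gradient, so it is divergence free. Lemma \ref{lm:horo}(c) then gives $|\Delta\alpha_{st}|\le Cx$. At $t=T$ we have $v_s(z)=-v_t(z)$, so $|\nabla\alpha_{st}|=\kappa_s+\kappa_t\ge c$ by Lemma \ref{lm:horo}(a). Inserting these bounds and $1/P\ge x/C$ into \eqref{eq:DG}, we find
\[
\Delta G_s\ge x\,\big(c\,\dot\psi(b_+-T)-C\psi(b_+-T)\big),
\]
with constants independent of $\lambda$. Now $\dot\psi(r)=\lambda r^{-2}\psi(r)$. If $c\lambda>C(b_+-b_-)^2$, the right hand side is non-negative, and it is positive when $T<b_+$. For $z\in W_B$ we have $T(s,z)<b_+$ for all $s$ near $b_-$. So (iii) follows from \eqref{eq:U0}.
\end{proof}

\section{The Carleman Estimate and the Support Theorem}\label{sec:carleman}

We use the standard Fourier analysis on the fibers of $S\cM$; see \cite{PSU23}. With $Y=[V,X]$, the structure equations read
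\[
[V,X]=Y,\qquad[V,Y]=-X,\qquad[X,Y]=KV .
\]
All three fields preserve the Liouville measure, to which the norms and inner products below refer. For a function $f$ on $\cM$ one has $Yf=df(v^\perp)$ and $(X^2+Y^2)f=\Delta f$. We write $u=\sum_ku_k$ with $Vu_k=iku_k$, and we set $\Pi_mu=\sum_{k\ge m}u_k$. The operators $X_\pm=\frac12(X\mp iY)$ shift the index $k$ by $\pm1$. The fiberwise Hilbert transform is $Hu=-i\sum_k\sgn(k)u_k$.

Let $u$ be a real even first integral. Then $Hu$ is real and
\begin{equation}\label{eq:hilbert}
X(Hu)=Yu_0 .
\end{equation}
This is a case of the commutator formula of \cite{PU}. To verify it, note that $u-iHu=u_0+2\sum_{k<0}u_k$. The equations $X_+u_{k-1}+X_-u_{k+1}=0$ then give $X(u-iHu)=(X_+-X_-)u_0=-iYu_0$.

\begin{proposition}\label{prop:carleman}
Let $U$ be a real even first integral on $S\cM$ and let $\Omega=U-iHU$. Let $m\ge1$ and $V_m=V-i(m-1)$. For all $u\in C_c^\infty(S\cM)$,
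\begin{equation}\label{eq:carleman}
\sum_{k\ge m}(k-m+1)\int_{S\cM}\big(\Delta U_0-(m-1)K\big)\,|(e^\Omega u)_k|^2\le\big\|V_m\Pi_{m+1}(e^\Omega Xu)\big\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $a=YU_0$, $X_a=X+ia$ and $Y_a=Y+iVa$. The function $a$ is real and has only the modes $\pm1$. By \eqref{eq:hilbert}, $X_a(e^\Omega u)=e^\Omega Xu$. Since $Va=-XU_0$, we have
\[
[V_m,X_a]=Y_a,\qquad[V_m,Y_a]=-X_a,\qquad[X_a,Y_a]=KV_m-i\big(\Delta U_0-(m-1)K\big).
\]
The first two relations imply $X_aV_m^2X_a-V_mX_a^2V_m=V_m[X_a,Y_a]-X_a^2$. The operators $X_a$ and $V_m$ are skew-symmetric. Taking $w=\Pi_m(e^\Omega u)$, we obtain the Pestov identity with a connection (cf.\ \cite{PSU12}):
\begin{equation}\label{eq:pestov}
\begin{aligned}
\|V_mX_aw\|^2-\|X_aw\|^2={}&\|X_aV_mw\|^2-(KV_mw,V_mw)\\
&+\sum_{k\ge m}(k-m+1)\int\big(\Delta U_0-(m-1)K\big)|w_k|^2 .
\end{aligned}
\end{equation}
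The smooth real function $r$ on $S\cM$ defined by $r(z,v_y(z))=\kappa_y(z)$ satisfies $Xr=K+r^2$. An integration by parts gives
\[
\|X_aV_mw\|^2-(KV_mw,V_mw)=\|(X_a+r)V_mw\|^2\ge0 .
\]
The left hand side of \eqref{eq:pestov} equals $\sum_{k\ge m-1}\big((k-m+1)^2-1\big)\|(X_aw)_k\|^2$. The terms with $k=m-1,m$ are non-positive, so it is at most $\|V_m\Pi_{m+1}X_aw\|^2$. Finally, $X_a$ shifts modes by $\pm1$, and hence $\Pi_{m+1}X_aw=\Pi_{m+1}X_a(e^\Omega u)=\Pi_{m+1}(e^\Omega Xu)$.
\end{proof}

\begin{proposition}\label{prop:flat}
Let $A$ be an open arc and $m\ge1$. Let $F\in C^\infty(SW_A)$ be flat at $A$, with $F_k=0$ for $|k|>m$. Suppose that $F$ integrates to zero over every oriented geodesic with both endpoints in $A$. Then $F=Xu$, where $u\in C^\infty(SW_A)$ is flat at $A$ and $u_k=0$ for $|k|\ge m$. If $F$ is even or odd in $v$, then $u$ has the opposite parity.
\end{proposition}

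\begin{proof}
We may assume $F$ is real. Set $u=\int_{-\infty}^0F\circ\varphi_t\,dt$ where the backward endpoint is in $A$, and $u=-\int_0^\infty F\circ\varphi_t\,dt$ where the forward endpoint is in $A$. These two open sets cover $SW_A$, the rays in question stay in $W_A$, and by hypothesis the two definitions agree on the overlap. So $u$ is real and smooth, $Xu=F$, and the statement on parity holds. By Lemma \ref{lm:integrals}(a) and its time reversal, $u$ is flat at $A$. It remains to show that $\Pi_mu=0$ over $W_B$ for each $B\Subset A$.

Choose $B\Subset B_1\Subset A$. Let $\chi\in C^\infty(M)$ have compact support in $W_{B_1}\cup B_1$ and equal $1$ near the closure of $W_B$ in $M$. The set $\supp\chi\cap\{K\ge0\}$ is a compact subset of $W_{B_1}$. By Proposition \ref{prop:weight} we can therefore fix $\sigma>0$ with $\sigma\Delta U_0^{B_1}\ge(m-1)K$ on $\supp\chi\cap\cM$. For $\tau>0$ let
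\[
U=\tau U^B+\sigma U^{B_1},\qquad\Omega=U-iHU .
\]
Then $\Delta U_0-(m-1)K\ge\tau\Delta U_0^B\ge0$ on $\supp\chi\cap\cM$. Let $\chi_\e=\chi_1(x/\e)$, where $\chi_1$ vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. We apply \eqref{eq:carleman} to $\chi_\e\chi u$, for which
\[
X(\chi_\e\chi u)=\chi_\e\chi F+\chi_\e(X\chi)u+(X\chi_\e)\chi u .
\]

We consider the contributions of these three terms to the right hand side of \eqref{eq:carleman}. The function $\Omega$, and hence $e^{\pm\Omega}$, has only modes $k\le0$. So $\Pi_{m+1}(e^\Omega F)=0$, and the first term contributes nothing. For fixed $\tau$, the function $|e^\Omega|=e^U$ is bounded, and $\|V\Omega\|_{L^2(S_z\cM)}\le2\|VU\|_{L^2(S_z\cM)}=O(1/x)$. Also, $X\chi_\e$ and $VX\chi_\e$ are uniformly bounded and supported in $\{\e\le x\le2\e\}$. Since $u$ is flat, the contribution of the third term tends to $0$ as $\e\to0$. For the same reason the contribution of the second term is bounded uniformly in $\e$. It is also \textit{independent of $\tau$}, because $U^B$ and $HU^B$ vanish on every fiber over $\supp d\chi$. Letting $\e\to0$, we obtain
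\begin{equation}\label{eq:tau}
\tau\int_{SW_B}\Delta U_0^B\;|\Pi_m(e^\Omega u)|^2\le C,
\end{equation}
with $C$ independent of $\tau$.

As $e^{-\Omega}$ has only modes $k\le0$, we have $\Pi_mu=\Pi_m\big(e^{-\Omega}\,\Pi_m(e^\Omega u)\big)$. Since $|e^{-\Omega}|=e^{-U}\le1$, this gives $\|\Pi_mu\|_{L^2(S_z\cM)}\le\|\Pi_m(e^\Omega u)\|_{L^2(S_z\cM)}$ for each $z\in W_B$. Thus \eqref{eq:tau} also holds with $\Pi_mu$ in place of $\Pi_m(e^\Omega u)$. Let $\tau\to\infty$ and use that $\Delta U_0^B>0$ on $W_B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:support}]
Let $A$ be an arc. We identify symmetric tensors with functions on $S\cM$, so that $d^s$ corresponds to $X$. In the collar, $f/x$ is a homogeneous polynomial of degree $m$ in $\mathsf c=\cos\theta$ and $\mathsf s=\sin\theta$, with smooth coefficients. We first make $f$ flat at $A$, by a local version of \cite[Proposition 3.15]{GGSU}.

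Suppose that $f=O(x^l)$ near $A$ for some $l\ge1$. For $0\le j\le m-1$, \eqref{eq:X} gives
\[
X\big(a(y)x^l\mathsf c^j\mathsf s^{m-1-j}\big)=a(y)x^l\big((l+m-1-j)\,\mathsf c^{j+1}\mathsf s^{m-1-j}-j\,\mathsf c^{j-1}\mathsf s^{m+1-j}\big)+O(x^{l+1}).
\]
We subtract such terms, cut off to the collar, for $j=m-1,\dots,0$ in turn. This does not change the integrals over geodesics with endpoints in $A$, and it leaves $f=a(y)x^l\mathsf s^m+O(x^{l+1})$. Let $\g_\delta$ be the geodesic with initial data $(x,y,\theta)=(\delta,y_0,\pi/2)$, where $y_0\in A$. By \eqref{eq:X}, both $x/\delta$ and $\mathsf s$ converge along $\g_\delta$ to $\sech t$ as $\delta\to0$. By \eqref{eq:out} and dominated convergence,
\[
0=\delta^{-l}If(\g_\delta)\longrightarrow a(y_0)\int_\R\sech^{l+m}t\,dt .
\]
Hence $a=0$. By induction and Borel's lemma, there is a tensor $p^{(0)}$ in $x^{2-m}C^\infty(\cM\cup A;S^{m-1}T^*M)$, with $p^{(0)}=0$ if $m=0$, such that $f-Xp^{(0)}$ is flat at $A$.

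Apply Proposition \ref{prop:flat} to $f-Xp^{(0)}$, with $\max(m,1)$ in place of $m$. If $m=0$, then $u=u_0$ is odd, so $u=0$ and $f=0$ on $W_A$. If $m\ge1$, then $u$ has parity $(-1)^{m-1}$ and only modes $|k|\le m-1$. So it is a symmetric tensor of rank $m-1$, and we take $p=p^{(0)}+u$. For $A=\pM$, apply the result to the complements of two different points. The two tensors so obtained agree, since both equal $\int_{-\infty}^0f\circ\varphi_t\,dt$ on a dense set.
\end{proof}

\section{Rigidity of Simple Surfaces}\label{sec:simple}

In this section we prove the following case of Theorem \ref{thm:wedge}.

\begin{proposition}\label{prop:simple}
Let $g$ and $g'$ be simple, with $D_g=D_{g'}$ on $(A\times A)\setminus\mathrm{diag}$. Then there is an isometry $\Psi:W_A\to W_A'$ which is the identity near $A$ in the coordinates \eqref{eq:normal}. It satisfies $\Psi(\g_B(t))=\g'_B(t)$ for all $B\Subset A$ and $t\in\R$.
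\end{proposition}

We assume the hypotheses of the proposition throughout the section. We identify the two collars over $A$ by the coordinates $(x,y)$, and the two unit tangent bundles over them by $(x,y,\theta)$. We orient both surfaces so that $V=\p_\theta$ there. By \eqref{eq:covectors}, $\g_B$ and $\g'_B$ have the same boundary covectors for each $B\Subset A$. We first need a local form of the boundary determination result of \cite{GGSU}. It follows from the comparison argument of \cite{LSU}.

\begin{lemma}\label{lm:jets}
The function $h-h'$ is flat at $A$.
\end{lemma}

\begin{proof}
Otherwise $h-h'=a(y)x^l+O(x^{l+1})$ over $A$, where $l\ge0$ and $a(y_0)\ne0$ for some $y_0\in A$. Exchanging the metrics if necessary, we have $h>h'$ on $Q\cap\cM$ for a neighborhood $Q$ of $y_0$. For small $\delta$, the $g$-geodesic $\g$ with initial data $(\delta,y_0,\pi/2)$ lies in $Q$ and has endpoints $y_1,y_2\in A$. For $T\ge1$, the $g'$-length of $\g|_{[-T,T]}$ is at most $2T-c$, with $c>0$ independent of $T$. Hence $D_{g'}(y_1,y_2)\le L(\g)-c=D_g(y_1,y_2)-c$, a contradiction.
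\end{proof}

Next we need first integrals with prescribed average and controlled growth. We derive them from \cite{Ept}; a more general surjectivity result is proved in \cite[Theorem 4]{EGre}.

\begin{lemma}\label{lm:surjective}
For every real $f\in C_c^\infty(\cM)$ there is a real, even, tempered first integral $u$ with $u_0=f$.
\end{lemma}

\begin{proof}
Let $\calN_gq=2\pi(Iq)_0$ be the normal operator on functions. Let $H_0^s$ and $H_b^l$ be the Sobolev spaces over $L^2(M,dV_g)$ defined by the vector fields vanishing on $\pM$ and tangent to $\pM$, respectively. We use the following results of \cite[Theorem 1, \S4 and \S6]{Ept}. The symmetric operator $\calN_g$ belongs to the class $\Psi_0^{-1,1,1}(M)$ of the $0$-calculus, and
\[
\|q\|_{L^2}\le C\|\calN_gq\|_{H_0^1},\qquad G\calN_g=Id-R .
\]
Here $G\in\Psi_0^{1,2,2}(M)$, and $R$ has order $-\infty$ and a polyhomogeneous kernel vanishing at least to first order at all three faces of the $0$-stretched product. By \cite[\S3]{Ept}, these three operators are bounded on the scale $H_0^s$, $s\in\R$, according to their orders, and $G$ maps $C_c^\infty(\cM)$ into $\bigcap_lH_b^l$. The commutator argument for tangential regularity in \cite[\S6]{Ept} writes any b-derivative of order $l+1$ of $Rq$ as a finite sum of $L^2$-bounded operators applied to b-derivatives of $q$ of order at most $l$. Thus $R:H_b^l\to H_b^{l+1}$.

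By the estimate, $\calN_g:L^2\to H_0^1$ has closed range. If $w\in H_0^{-1}$ annihilates the range, then $\calN_gw=0$. It follows that $w=Rw\in L^2$, and so $w=0$. Hence $2\pi f=\calN_gq$ for some real $q\in L^2$. The identity $q=2\pi Gf+Rq$ shows inductively that $q\in H_b^l$ for all $l$. By Sobolev embedding in the variables $(\log x,y)$, all b-derivatives of $q$ are $O(x^{1/2})$. By Lemma \ref{lm:integrals}(b), $u=Iq$ has the required properties.
\end{proof}

\begin{lemma}\label{lm:transfer}
For every real $f\in C_c^\infty(\cM)$ there is a real $f'\in C^\infty(W_A')$, flat at $A$, such that
\begin{equation}\label{eq:flux}
\int_{\g_B}Yf\,dt=\int_{\g'_B}Y'f'\,dt\qquad\text{for all }B\Subset A .
\end{equation}
If $f=0$ on $W_B$ for some $B\Subset A$, then $f'=0$ on $W'_B$.
\end{lemma}

\begin{proof}
Let $u$ be given by Lemma \ref{lm:surjective}. Every oriented $g'$-geodesic which meets $W'_A$ has an end in $A$. We assign to it the value of $u$ on the $g$-geodesic with the same boundary covector at that end. If both ends are in $A$, the two values agree by \eqref{eq:covectors}. This defines a real even first integral $u'$ of $g'$ on $SW'_A$.

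We claim that $u'-u$ is flat at $A$. By Lemma \ref{lm:jets} and \eqref{eq:X}, the coefficients of $X'-X$ are flat at $A$. Since $u$ is tempered, $X'u=(X'-X)u$ is flat at $A$. Recall that $u$ extends continuously to $x=0$ in the coordinates $(x,y,\eta)$, and note that $\eta=(h/h')\eta'$ with $h/h'\to1$. Therefore $u\circ\varphi'_t\to u'$ as $t\to\infty$ on outgoing vectors near $A$, and on these vectors
\[
u'-u=\int_0^\infty(X'u)\circ\varphi'_t\,dt .
\]
The claim follows from Lemma \ref{lm:integrals}(a) and the evenness of $u'-u$.

Set $f'=u'_0$. It is flat at $A$, because $u_0=f$ vanishes near $\pM$. The Hilbert transforms of the two metrics are the same operator in the variable $\theta$. This operator commutes with b-derivatives and is bounded on Sobolev spaces of the circle, so $Hu'-Hu$ is flat at $A$. By \eqref{eq:hilbert}, the left hand side of \eqref{eq:flux} is the difference of the limits of $Hu$ at the two ends of $\g_B$. The right hand side is the corresponding difference for $Hu'$, or equivalently for $Hu$, at the ends of $\g'_B$. Near $\pM$ we have $X(Hu)=Yf=0$, so $Hu$ also extends continuously to $x=0$ in the coordinates $(x,y,\eta)$. As $\g_B$ and $\g'_B$ have the same boundary covectors, \eqref{eq:flux} follows.

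Suppose that $f=0$ on $W_B$. By \eqref{eq:flux}, $Y'f'$ integrates to zero over all $g'$-geodesics with both endpoints in $B$. Proposition \ref{prop:flat} with $m=1$ gives $Y'f'=X'p$ for a real function $p$ on $W'_B$ which is flat at $B$. These are the Cauchy--Riemann equations for the conformal structure of $g'$, which is smooth up to $\p M'$. So one of the functions $f'\pm ip$ is holomorphic on the connected set $W'_B$ and vanishes on the boundary arc $B$. It must vanish identically.
\end{proof}

\begin{lemma}\label{lm:three}
Let $B_1,B_2,B_3\Subset A$ be distinct. The geodesics $\g_{B_1},\g_{B_2},\g_{B_3}$ have a common point if and only if $\g'_{B_1},\g'_{B_2},\g'_{B_3}$ do.
\end{lemma}

\begin{proof}
Either condition forces the endpoints to interlace pairwise. So we may label the arcs as $B_j=(a_j,b_j)$ with $a_1<a_2<a_3<b_1<b_2<b_3$. The geodesic $\g_{B_2}$ starts in $W_{B_1}$ and leaves it at a time $t_1$. It enters $W_{B_3}$ at a time $t_3$ and then stays there. The three geodesics have a common point exactly when $t_1=t_3$, and
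\[
t_3\le t_1\iff\g_{B_2}\subset\ov{W_{B_1}}\cup\ov{W_{B_3}} .
\]
Define $t_1',t_3'$ in the same way. We claim that
\begin{equation}\label{eq:order}
t_3\le t_1\iff t'_3\le t'_1 .
\end{equation}
Suppose that $t_3'\le t_1'$ but $t_3>t_1$. Then a piece of $\g_{B_2}$ lies outside $\ov{W_{B_1}}\cup\ov{W_{B_3}}$. Choose a real $f\in C_c^\infty(\cM)$, supported outside this union, whose normal derivative has non-zero integral along $\g_{B_2}$. By Lemma \ref{lm:transfer}, $f'$ vanishes on $W'_{B_1}\cup W'_{B_3}$. Hence $df'$ vanishes along $\g'_{B_2}$, which contradicts \eqref{eq:flux}. Exchanging the metrics proves the other implication in \eqref{eq:order}.

Now suppose that $t_3=t_1$ but $t_3'<t_1'$. Replace $B_1$ by a slightly smaller arc $\td B_1\Subset B_1$. This strictly decreases $t_1$, while the inequality $t_3'<t_1'$ persists. We get a contradiction with \eqref{eq:order}. So $t_3=t_1$ implies $t_3'=t_1'$, and the converse follows by symmetry.
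\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:simple}]
Let $z\in W_A$. The geodesics $\g_B$, $B\Subset A$, which pass through $z$ fill a non-empty open set of directions. Any two of the corresponding geodesics $\g'_B$ meet exactly once. By Lemma \ref{lm:three}, they all pass through a single point, which we call $\Psi(z)$. The same construction with the metrics exchanged gives an inverse. So $\Psi:W_A\to W'_A$ is a bijection which maps $\g_B$ onto $\g'_B$, and hence $W_B$ onto $W'_B$, for all $B\Subset A$. It is smooth, since $\Psi(z)$ is the transversal intersection of two geodesics which can be chosen to depend smoothly on $z$.

Each point of $W_A$ has a neighborhood $O$ for which there is an open interval $J\subset A$ with the following property: for $(z,y)\in O\times J$, the geodesic from $y$ through $z$ has its other endpoint in $A$. By \eqref{eq:covectors} and \eqref{eq:busemann}, $\p_y\beta(z,y)=\p_y\beta'(\Psi(z),y)$ on $O\times J$. Thus
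\[
\beta'(\Psi(z),y)=\beta(z,y)+\mu(z)
\]
there, for a smooth function $\mu$. We differentiate in a direction $\xi$ which is a positive multiple of $-v_y(z)$. The vector $d\Psi(\xi)$ is tangent to the $g'$-geodesic joining $\Psi(z)$ to $y$, so
\[
|d\Psi(\xi)|_{g'}^2=\big(|\xi|_g+d\mu(\xi)\big)^2 .
\]
This holds on an open cone. On that cone, the odd function $|\xi|_g\,d\mu(\xi)$ therefore agrees with a quadratic form. Both are real analytic for $\xi\ne0$, so both vanish. Hence $d\mu=0$ and $\Psi^*g'=g$.

It remains to identify $\Psi$ near $A$. The wedges are convex, so $\Psi$ preserves distances. Let $y\in A$ and let $\td z\to y$. Then $\Psi(\td z)\to y$, because $\Psi(W_B)=W'_B$ for all small arcs $B$ around $y$. It follows that $\beta'(\Psi(z),y)-\beta(z,y)$ is a constant $\nu(y)$, independent of $z\in W_A$. On the geodesic from $y_1$ to $y_2$ we have $\beta(z,y_1)+\beta(z,y_2)=D_g(y_1,y_2)$, and likewise for $g'$. So $\nu(y_1)+\nu(y_2)=0$ for all distinct $y_1,y_2\in A$, which forces $\nu=0$. In particular $\Psi(\g_B(t))=\g'_B(t)$, since $t=\beta(\g_B(t),y_1)$ for $B=(y_1,y_2)$. Finally, by \eqref{eq:busemann}, the point $z$ with collar coordinates $(x,y)$ is characterized by $\p_y\beta(z,y)=0$ and $\beta(z,y)=\log x$. The same is true for $g'$, so $\Psi(x,y)=(x,y)$ near $A$.
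\end{proof}

\section{General Surfaces and Proofs of the Rigidity Theorems}\label{sec:general}

We derive two local statements from Proposition \ref{prop:simple} by placing small pieces of the given surfaces inside simple ones. The first is at infinity.

\begin{lemma}\label{lm:infinity}
On any AH surface, $D_g$ is smooth at all pairs of distinct, sufficiently close boundary points. If two AH surfaces satisfy $D_g=D_{g'}$ on $(A\times A)\setminus\mathrm{diag}$, then $h=h'$ in a neighborhood of $A$.
\end{lemma}

\begin{proof}
Fix a boundary point and choose the coordinate $y$ so that the point is $y=0$ and $h(0,y)=1$. The hyperbolic disc has the form \eqref{eq:normal} with coefficient $h_0=1-x^2/4$, where $0<x<2$ and $y\in\R/2\pi\mathbb Z$. Let $\chi\in C_c^\infty(\R^2)$ equal $1$ near the origin, and define a metric $\td g$ on the disc by the coefficient
\[
\td h=h_0+\chi(x/\delta,y/\delta)\,(h-h_0).
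\]
Since $h-h_0=O(x)$, formula \eqref{eq:K} shows that $\td g$ has curvature $-1+O(\delta)$. For small $\delta$ it is a negatively curved AH metric on a disc, and so it is simple. By Lemma \ref{lm:minimizers}(a), applied to both metrics, $D_{\td g}=D_g$ for pairs of points near $y=0$. This proves the first statement. For the second, carry out the construction for $g$ and for $g'$ at a point of $A$, and apply Proposition \ref{prop:simple} to a small arc around that point.
\end{proof}

The second statement is in the interior. It is a form of local rigidity at finite distance, for which compare \cite{AL}; we obtain it as a consequence of the AH result.

\begin{lemma}\label{lm:interior}
Let $g,g'$ be smooth metrics defined near a point $z_0$ of a surface, and let $\g$ be a $g$-geodesic with $\g(0)=z_0$. Assume that $Z=\supp(g'-g)$ lies on one side of $\g$ and meets it only at $z_0$. Assume also that, for each small $r>0$ and each $g$-geodesic $\sigma$ sufficiently close to $\g$ on $[-r,r]$, there is a $g'$-geodesic $\sigma'$ on $[-r,r]$ with $\sigma'(t)=\sigma(t)$ for $t$ near $\pm r$. Then there is an isometry from $g$ to $g'$, defined near $z_0$, which is the identity on the other side of $\g$.
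\end{lemma}

\begin{proof}
Simplicity is preserved by $C^\infty$-small perturbations supported in a fixed compact set. Indeed, only a compact set of geodesics is affected, and both escape to infinity and the non-vanishing of the Wronskian $\calW$ in Lemma \ref{lm:horo} are open conditions.

Fix a simple AH surface which contains a Euclidean unit disc. For instance, take $d\varrho^2+w(\varrho)^2dy^2$ with $w$ convex, $w=\varrho$ for $\varrho\le1$ and $w=e^\varrho$ for large $\varrho$. After multiplying $g$ and $g'$ by a large constant, $g$ is as close as we wish to the Euclidean metric on the unit disc in normal coordinates at $z_0$. Gluing with a cutoff, we obtain a simple AH metric $\td g$ which equals $g$ near $z_0$. The tensor $g'-g$ vanishes to infinite order at $z_0$. Hence
\[
\td g'=\td g+\chi(\cdot/\delta)\,(g'-g)
\]
is also simple for small $\delta$, where $\chi$ is a cutoff equal to $1$ near $z_0$. The geodesic $\g$ extends to a $\td g$-geodesic $\g_B$. Of the two arcs which it bounds, we choose $B$ so that the compact set $\td Z=\supp(\td g'-\td g)$ meets $\ov{W_B}$ only at $z_0$.

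Fix $r$ so small that $\td g=g$ and $\td g'=g'$ near $\g([-r,r])$. Let $A$ be an arc slightly larger than $B$, with $B\Subset A$. As $A$ shrinks to $\ov B$, the set $\td Z\cap W_A$ shrinks to $z_0$, and the $\td g$-geodesics with endpoints in $A$ which meet $\td Z$ converge to $\g_B$. So each of them meets $\td Z$ only in the interior of a piece $\sigma$ as in the hypothesis. Since $\g$ is also a $g'$-geodesic, $\sigma'$ is close to $\g$ as well. Replacing $\sigma$ by $\sigma'$ thus yields a $\td g'$-geodesic with the same endpoints and the same renormalized length. The $\td g$-geodesics which miss $\td Z$ are themselves $\td g'$-geodesics. As both metrics are simple, $D_{\td g}=D_{\td g'}$ on $(A\times A)\setminus\mathrm{diag}$.

Proposition \ref{prop:simple} now gives an isometry on $W_A$, which is a neighborhood of $z_0$. It is the identity on $W_B$, because the geodesics with both endpoints in $B$ are the same for the two metrics.
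\end{proof}

We now prove the two rigidity theorems.

\begin{proof}[Proof of Theorem \ref{thm:wedge}]
Choose the coordinate $y$ so that $A=(-1,1)$. By Lemma \ref{lm:minimizers}(b), for each $B=(y_1,y_2)\Subset A$ the minimizing geodesics $\g_B$ and $\g'_B$ are unique and depend smoothly on $(y_1,y_2)$. The map $(y_1,y_2)\mapsto(y_1,-\p_{y_1}D_g)$ has a smooth left inverse, namely the map from a boundary covector to the pair of endpoints. So it is a local diffeomorphism, and every geodesic close to some $\g_B$ is again of this form. The curves $\g_B$ and $\g'_B$ have the same boundary covectors and the same renormalized length. By Lemma \ref{lm:infinity}, in collar coordinates
\begin{equation}\label{eq:tails}
\g_B(t)=\g'_B(t)\quad\text{for large }|t|,\text{ locally uniformly in }B .
\end{equation}
If $B$ is a small arc near a given point of $A$, then $\g_B$ is a short geodesic of the simple metric constructed in Lemma \ref{lm:infinity}, and \eqref{eq:tails} holds for all $t$.

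\smallskip
\textit{Coordinates on the wedge.} We claim that
\[
\Phi:(0,1)\times\R\to\cM,\qquad\Phi(s,t)=\g_{(-s,s)}(t),
\]
is a diffeomorphism onto $W_A$. Let $j_1,j_2$ be the normal components of $\p_{y_1}\g_B$ and $\p_{y_2}\g_B$. By \eqref{eq:end}, each is a Jacobi solution which is unbounded at one end and tends to zero at the other. A solution which tends to zero at one end is a limit of solutions with a zero far out toward that end. If it had a zero itself, $\g_B$ would have conjugate points, which is impossible for a minimizing geodesic. So $j_1j_2$ never vanishes. For short arcs $j_1j_2<0$, since on a simple surface enlarging $B$ at either end enlarges $W_B$. By connectedness, $j_1j_2<0$ for all $B$. The normal component $j_2-j_1$ of $\p_s\Phi$ is therefore non-zero, and $\Phi$ is a local diffeomorphism.

Next, $\g_B$ and $\g_{B_1}$ are disjoint whenever $B\Subset B_1\Subset A$. Indeed, two distinct complete minimizing geodesics meet at most once, and transversally. The number of intersections is thus locally constant on the connected set of such pairs $(B,B_1)$, and it is zero when $B$ is very short. In particular $\Phi$ is injective.

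Fix $s_0<1$. The closures in $M$ of the curves $\g_{(-s,s)}$ depend continuously on $s$ and shrink to a point as $s\to0$. Hence the closure in $M$ of the open set $O=\Phi(\{s<s_0\})$ is $O\cup\g_{(-s_0,s_0)}\cup[-s_0,s_0]$. The interior of a small half-disc around a point of $(-s_0,s_0)$ meets $O$ but not its frontier, so it lies in $O$. For $B\Subset(-s_0,s_0)$, the geodesic $\g_B$ starts in $O$ and misses $\g_{(-s_0,s_0)}$, so it lies in $O$ as well. This proves the claim and shows that $W_A\cup A$ is open.

The same holds for $g'$. Set $\Psi=\Phi'\circ\Phi^{-1}$. By \eqref{eq:tails} and the sentence after it, $\Psi$ is the identity near $A$ in collar coordinates. We use $\Psi$ to regard $g'$ as a metric on $W_A$, and we must show that $Z=\supp(g'-g)$ is empty. We know that $Z\cap\{s\le s_0\}$ is compact for each $s_0<1$. We also know that the lines $s=\mathrm{const}$ are geodesics of both metrics, with arclength parameter $t$.

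\smallskip
\textit{Continuation into the wedge.} Suppose that $Z\ne\emptyset$. Let $s_*>0$ be the minimum of $s$ on $Z$. Fix $s_0\in(s_*,1)$ and $T$ such that $Z_0=Z\cap\{s\le s_0\}$ lies in $\{|t|<T\}$. Over $|t|\le T$, the $g$-geodesics close to $\{s=s_*\}$ are graphs $s=s(t)$. They solve a smooth second order equation which the constants also solve, and so $|\ddot s|\le C|\dot s|$. Fix $\Lambda>C$. For small $\delta>0$, let $z_0=(s_1,t_1)$ be a point where $s-\delta e^{\Lambda t}$ attains its minimum $c_0$ on $Z_0$. Then $s_1\to s_*$ as $\delta\to0$, and $Z_0$ lies on or above the curve $s=c_0+\delta e^{\Lambda t}$.

Let $\g$ be the $g$-geodesic tangent to this curve at $z_0$. Its slope is positive and satisfies $|\log(\dot s(t)/\dot s(t_1))|\le C|t-t_1|$. So the slope is smaller than $\delta\Lambda e^{\Lambda t}$ for $t>t_1$ and larger for $t<t_1$. Hence $\g$ lies strictly below the curve for $|t|\le T$, $t\ne t_1$. As $\delta\to0$, the closure of $\g$ in $M$ converges to that of $\g_{(-s_*,s_*)}$. Thus for small $\delta$ we have $\g=\g_B$ for some $B\Subset(-s_0,s_0)$, and the two remaining parts of $\g$ avoid $Z_0$. We conclude that $\g$ meets $Z$ only at $z_0$, and that near $z_0$ the set $Z$ lies on one side of $\g$.

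Given a small $r>0$, every $g$-geodesic sufficiently close to $\g$ is of the form $\g_{B_1}$, and it avoids $Z$ except at times within $r/2$ of the time at which $\g$ passes through $z_0$. By \eqref{eq:tails} and uniqueness for the geodesic equation, $\g'_{B_1}$ agrees with $\g_{B_1}$ on both half-lines outside that time interval. So Lemma \ref{lm:interior} applies. It gives an isometry from $g$ to $g'$ near $z_0$ which is the identity below $\g$. The lines $s=\mathrm{const}$ cross $\g$ transversally near $z_0$, and they are geodesics of both metrics with the same parametrization. The isometry must fix them pointwise, so it is the identity near $z_0$. Hence $g=g'$ near $z_0$, which contradicts $z_0\in Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
The function $D_g$ is smooth by \eqref{eq:smooth}. Let $A$ be the complement of a point in $\pM$, so that $W_A=\cM$. Theorem \ref{thm:wedge} gives an isometry $\Psi$ of $\cM$ onto an open subset of $\cM'$. Since $g$ is complete and $\cM'$ is connected, $\Psi$ is onto. A second choice of $A$ gives an isometry which agrees with $\Psi$ near a boundary point, and hence everywhere. So $\Psi$ is the identity in collar coordinates near all of $\pM$, and it extends to the required diffeomorphism.
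\end{proof}

\begin{remark}
The lens data of an AH surface consist of the scattering map $(y_-,\eta_-)\mapsto(y_+,\eta_+)$ and the renormalized length $L$. By Lemma \ref{lm:minimizers}(b) they determine $D_g$. So by Lemma \ref{lm:infinity}, two AH surfaces with the same lens data agree on a collar $\{x\le\e\}$, and the strictly convex compact surfaces $\{x\ge\e\}$ then have the same lens data. Thus lens rigidity for AH surfaces, with or without trapping and conjugate points, reduces to the compact problem. In particular, the global result of \cite{AL} carries over to non-trapping AH surfaces.
\end{remark}

\begin{thebibliography}{CKNV12}

\bibitem[AL25]{AL} S. Alexakis and M. Lassas. Lens rigidity in 2D: The reconstruction of a Riemann surface from its geodesic lengths. Preprint, arXiv:2510.27085, 2025.

\bibitem[CKNV12]{CKNV} B. Czech, J. L. Karczmarek, F. Nogueira, and M. Van Raamsdonk. The gravity dual of a density matrix. \textit{Classical Quantum Gravity}, 29:155009, 2012.

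\bibitem[Ept22]{Ept} N. Eptaminitakis. Stability estimates for the X-ray transform on simple asymptotically hyperbolic manifolds. \textit{Pure Appl. Anal.}, 4, 2022. Cited by the section numbers of arXiv:2104.01674.

\bibitem[EG21]{EG} N. Eptaminitakis and C. R. Graham. Local X-ray transform on asymptotically hyperbolic manifolds via projective compactification. \textit{New Zealand J. Math.}, 52:733--763, 2021.

\bibitem[EG26]{EGre} N. Eptaminitakis and H. Grebnev. The non-Abelian X-ray transform on simple asymptotically hyperbolic surfaces. Preprint, arXiv:2611.02264, 2026.

\bibitem[EMZ25]{EMZ} N. Eptaminitakis, F. Monard, and Y. J. Zou. Tensor tomography on asymptotically hyperbolic surfaces. Preprint, arXiv:2510.04144, 2025.

\bibitem[GGSU19]{GGSU} C. R. Graham, C. Guillarmou, P. Stefanov, and G. Uhlmann. X-ray transform and boundary rigidity for asymptotically hyperbolic manifolds. \textit{Ann. Inst. Fourier}, 69(7):2857--2919, 2019.

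\bibitem[HM26]{HM} T. Humbert and S. Mu\~noz-Thon. Boundary rigidity in a fixed conformal class for asymptotically hyperbolic manifolds. Preprint, arXiv:2606.25940, 2026.

\bibitem[LSU03]{LSU} M. Lassas, V. Sharafutdinov, and G. Uhlmann. Semiglobal boundary rigidity for Riemannian metrics. \textit{Math. Ann.}, 325:767--793, 2003.

\bibitem[Lef20]{Lef} T. Lefeuvre. Boundary rigidity of negatively-curved asymptotically hyperbolic surfaces. \textit{Comment. Math. Helv.}, 95(1):129--166, 2020.

\bibitem[Mic81]{Mic} R. Michel. Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques. \textit{Invent. Math.}, 65:71--83, 1981.

\bibitem[Ota90]{Ota} J.-P. Otal. Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative. \textit{Ann. of Math. (2)}, 131:151--162, 1990.

\bibitem[PSU12]{PSU12} G. P. Paternain, M. Salo, and G. Uhlmann. The attenuated ray transform for connections and Higgs fields. \textit{Geom. Funct. Anal.}, 22:1460--1489, 2012.

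\bibitem[PSU13]{PSU13} G. P. Paternain, M. Salo, and G. Uhlmann. Tensor tomography on surfaces. \textit{Invent. Math.}, 193:229--247, 2013.

\bibitem[PSU23]{PSU23} G. P. Paternain, M. Salo, and G. Uhlmann. \textit{Geometric Inverse Problems: With Emphasis on Two Dimensions}. Cambridge University Press, 2023.

\bibitem[PU05]{PU} L. Pestov and G. Uhlmann. Two dimensional compact simple Riemannian manifolds are boundary distance rigid. \textit{Ann. of Math. (2)}, 161:1093--1110, 2005.

\bibitem[PR04]{PR} M. Porrati and R. Rabadan. Boundary rigidity and holography. \textit{J. High Energy Phys.}, 2004(01):034, 2004.

\bibitem[RT06]{RT} S. Ryu and T. Takayanagi. Holographic derivation of entanglement entropy from the anti-de Sitter space/conformal field theory correspondence. \textit{Phys. Rev. Lett.}, 96:181602, 2006.

\bibitem[SU11]{SU} M. Salo and G. Uhlmann. The attenuated ray transform on simple surfaces. \textit{J. Differential Geom.}, 88:161--187, 2011.

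\bibitem[SUV21]{SUV} P. Stefanov, G. Uhlmann, and A. Vasy. Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge. \textit{Ann. of Math. (2)}, 194:1--95, 2021.

\bibitem[UV16]{UV} G. Uhlmann and A. Vasy. The inverse problem for the local geodesic ray transform. \textit{Invent. Math.}, 205:83--120, 2016.

\end{thebibliography}
\end{document}
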